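\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\by{{\bf y}}
\def\bz{{\bf z}}
\def\hN{\hat N}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{A Strengthening of the Lieb--Schultz--Mattis Theorem via Stable Polynomials and Applications to Spin Gaps and Magnetization Plateaus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A quantum lattice gas has a plateau if its ground state density is constant on an interval of chemical potentials. Theorems of Lieb--Schultz--Mattis type say that a gapped system with a fractional number of particles per unit cell has degenerate ground states. They do not decide whether a given model has such a phase.

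We show that the unfrustrated XXZ models have no fractional plateau, for any spin and on any periodic lattice in any dimension. This class contains hard-core bosons and the bipartite Heisenberg antiferromagnets. For the Heisenberg antiferromagnet with half-odd-integer spin on $\Z^d$, we deduce that the singlet--triplet gap closes polynomially fast and that imaginary-time correlations decay no faster than a power. For $d=1$ this gives the gaplessness predicted by Haldane, with no assumption that the ground state is unique. The proof treats ground state correlations as inner products of real stable polynomials.
\end{abstract}

\section{Introduction}
Fix integers $d,q\geq1$, and call the elements of $\Z^d\times[q]$ \emph{sites}. The $q$ sites above a point of $\Z^d$ form a \emph{cell}. Each site $x$ is a two-level system, empty or occupied. The operator $a_x^\dagger$ fills it, $a_x$ empties it, and $n_x=a_x^\dagger a_x$. Operators at different sites commute. Consider the Hamiltonian
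\begin{equation}\label{eq:H}
H=\sum_{\{x,y\}}\Big(-J_{xy}(a_x^\dagger a_y+a_y^\dagger a_x)+U_{xy}n_xn_y\Big)+\sum_xv_xn_x .
\end{equation}
We assume that the coefficients are real, $\Z^d$-invariant and of finite range, that the pairs with $J_{xy}>0$ form a connected graph, and that
\begin{equation}\label{eq:cond}
|U_{xy}|\leq 2J_{xy}\qquad\text{for all }x\neq y.
\end{equation}
Let $E_L(N)$ be the lowest energy of $N$ particles on the torus of side $L$. The zero temperature \emph{pressure} is the convex function
$$P(\mu)=\lim_{L\to\infty}L^{-d}\max_N\big(\mu N-E_L(N)\big).$$
Its subgradients at $\mu$ are the \emph{densities} at $\mu$, measured in particles per cell. A \emph{plateau} is an open interval on which $P$ is affine. We ask at which densities a plateau can occur. The question has two standard readings.

\paragraph{Lattice bosons:} For $U=0$, \eqref{eq:H} is the hard-core Bose gas, and a plateau is a Mott insulator. Insulators exist at integer density \cite{ALSSY04}. None is expected at any other density.

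\paragraph{Antiferromagnets:} A bipartite Heisenberg antiferromagnet of any spin can be put in the form \eqref{eq:H} with $U=2J$. Then $\mu$ is the magnetic field, and $P'$ is the magnetization curve up to an additive constant. A plateau around zero field is a spin gap. Haldane \cite{Hal83} predicted that the chains of spin $\frac12,\frac32,\frac52,\dots$ have no gap.

\medskip
The general results on this question descend from the theorem of Lieb, Schultz and Mattis \cite{LSM61}. Affleck and Lieb \cite{AL86} proved that a half-odd-integer chain is gapless or has more than one ground state. Aizenman and Nachtergaele \cite{AN94} proved a related dichotomy between slow decay of correlations and dimerization. Oshikawa, Yamanaka and Affleck \cite{OYA97} extended the argument to plateaus, and versions in higher dimensions are given in \cite{Osh00,Has04,NS07,BBDF21}.

All of these results allow a gapped phase at fractional density, provided that it is degenerate. It could be a crystal, a valence bond solid or a topologically ordered liquid. Such phases exist in other models with the same symmetries, so symmetry alone cannot exclude them. The published results that we know to exclude them for \eqref{eq:H} use special structure. The spin-$\frac12$ chain is exactly solvable \cite{YY66} and is tied to the six-vertex model (see \cite{Rya26}). For $d\geq2$, reflection positivity gives long-range order in many cases at half filling \cite{DLS78,KLS88a,KLS88b,ALSSY04}. Those papers do not cover other densities, or the spin-$\frac12$ Heisenberg model on $\Z^2$.

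We answer the question for the whole class \eqref{eq:H}--\eqref{eq:cond}. Our tool comes from the work of Anari and Oveis Gharan \cite{AO17} on permanent inequalities. They evaluate the inner product of two real stable polynomials one coordinate at a time, with the operators $1+\partial_{y_i}\partial_{z_i}$. Every intermediate polynomial is \emph{bistable}, and this reduces their problem to an inequality in two variables. A ground state expectation $\ip{\psi,O\psi}$ is an inner product of the same kind. We use their contraction, and the same two-variable inequality, to bound density correlations in terms of the one-particle Green function.

\subsection{Our Contributions}
For a function $f$ we write $D_\delta f(\mu)=f(\mu+\delta)+f(\mu-\delta)-2f(\mu)$. The constants in the following statements depend only on $H$.

\begin{theorem}\label{thm:main}
There is $\delta_0>0$ such that the following holds. If no density at $\mu$ is an integer, then
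$$D_\delta P(\mu)\geq\delta^{20d}\qquad\text{for all }0<\delta\leq\delta_0 .$$
In particular, the density on every plateau is an integer.
\end{theorem}

For $d=1$ this is the quantization rule of \cite{OYA97}, with the period of the Hamiltonian in place of the unknown period of the ground state. For $q=1$ it says that the only insulators of hard-core bosons on $\Z^d$ are the empty and the full lattice. The constant $2$ in \eqref{eq:cond} cannot be increased, since the nearest neighbor chain has a plateau at density $\frac12$ whenever $U>2J$ \cite{YY66}.

The next two theorems concern finite tori. The first bounds the charge gap.

\begin{theorem}\label{thm:gap}
If $\dist(N/L^d,\Z)\geq L^{-1/2}$, then
$$0\leq E_L(N+1)+E_L(N-1)-2E_L(N)\leq CL^{-1/(20d)}.$$
\end{theorem}

The second shows that the low energy excitations are visible to a single-site operator. The bound is uniform in the volume, so it survives in the thermodynamic limit. Let $\hN=\sum_xn_x$ and $\sigma_x=a_x+a_x^\dagger$.

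\begin{theorem}\label{thm:corr}
Let $\psi$ be a normalized ground state of $H-\mu\hN$ on the torus of side $L$, with $N$ particles, where $\dist(N/L^d,\Z)\geq L^{-1/2}$. Let $K$ be $H-\mu\hN$ minus its lowest eigenvalue. Then
$$\max_x\ip{\psi,\sigma_xe^{-tK}\sigma_x\psi}\geq\tfrac13t^{-5d}\qquad\text{for all }t_0\leq t\leq L^{1/(50d)}.$$
\end{theorem}

For the Heisenberg model these statements take the following form.

\begin{corollary}\label{cor:heis}
Consider the nearest neighbor spin-$S$ Heisenberg antiferromagnet on $\Z^d$, $d\geq1$. A plateau with magnetization $M$ per spin requires $S-M\in\Z$. If $S\in\{\frac12,\frac32,\dots\}$, then at zero field and on tori of even side $L$:
\begin{enumerate}
\item the singlet--triplet gap is at most $CL^{-1/(20d)}$;
\item $\ip{\psi,S_0^{(1)}e^{-tK}S_0^{(1)}\psi}\geq\frac1{12}t^{-5d}$ for $t_0\leq t\leq L^{1/(50d)}$;
\item for $d=1$, $\sum_{j=1}^{L/2}j\,|\ip{\psi,{\bf S}_0\cdot{\bf S}_j\psi}|\to\infty$ as $L\to\infty$.
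\end{enumerate}
\end{corollary}

We have not optimized the exponents. We do not prove long-range order, or uniqueness of the infinite volume ground state.

Several ingredients besides \cite{AO17} are borrowed. The stability of the evolution $e^{-tH}$ is a form of the quantum Lee--Yang theorem of Asano, Suzuki and Fisher \cite{Asa70,SF71}; see also \cite{BBL09,WBGL26}. Our finite size criterion is modeled on Simon's inequality and its derivation from Ward identities \cite{Sim80,AS80}. The locality estimates follow \cite{BKR78,HK06}. Tilted boundary conditions were brought to this subject by Yao and Oshikawa \cite{YO20}, and our last step is the argument of Aizenman, Goldstein and Lebowitz \cite{AGL01}. What we add is that, under stability, a gap for adding one particle forces the whole particle configuration to be mixing on a thick cylinder. This removes the degenerate alternative.

\paragraph{Structure of the paper.}
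Section \ref{sec:prelim} collects facts about stable polynomials and applies them to ground states. Section \ref{sec:app} derives Theorems \ref{thm:gap} and \ref{thm:corr} and Corollary \ref{cor:heis}. The last two sections prove Theorem \ref{thm:main}. In Section \ref{sec:decay} we show that a nearly affine pressure forces exponential decay, and in Section \ref{sec:int} that this decay forces an integer density.

\section{Preliminaries}\label{sec:prelim}
The letters $c,C$ denote positive constants that depend only on $H$ and may change from line to line. We write $O(\delta^\infty)$ for a quantity bounded by $C_k\delta^k$ for every $k$, where $C_k$ depends only on $H$ and $k$. The distance between two sites is the $\ell^\infty$ distance between their cells, and $r\geq1$ bounds the range of $H$.

A \emph{torus} is a set $\Lambda=(\Z^d/\Gamma)\times[q]$, where $\Gamma$ is a subgroup of finite index whose nonzero elements have $\ell^\infty$ norm greater than $2r$. It inherits the Hamiltonian and the quotient distance. We write $V$ for its number of cells. A ball of radius $R\geq1$ in any torus has at most $CR^d$ sites, and at most $CR^{d-1}$ interacting pairs leave it.

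\subsection{Stable Polynomials}
A real polynomial is \emph{real stable} if it does not vanish when all variables have positive imaginary part, or if it is identically zero. Following \cite{AO17}, a polynomial $p(\by,\bz)$ in two groups of variables is \emph{bistable} if $p(\by,-\bz)$ is real stable. The groups may have different sizes. A real stable polynomial in either group alone is bistable.

\begin{fact}[see \cite{COSW04,BBL09}]\label{fact:closure}
Elementary symmetric polynomials are real stable. Real stability is preserved by products, by identifying variables, by substituting real numbers for variables, and by limits of polynomials of bounded degree.
\end{fact}

\begin{fact}[{\cite[Lemma 4.4]{AO17}}]\label{fact:contract}
If $p$ is multilinear and bistable, then so is $(1+\partial_{y_i}\partial_{z_i})p|_{y_i=z_i=0}$.
\end{fact}

\begin{fact}[{\cite[Theorem 5.6]{Bra07}}]\label{fact:rayleigh}
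If $p$ is multilinear and real stable, then $\partial_ip\,\partial_jp\geq p\,\partial_i\partial_jp$ at every real point. In particular, if $\alpha yz+\beta y+\gamma z+\kappa$ is bistable, then $\alpha\kappa\geq\beta\gamma$.
\end{fact}

\begin{fact}[{\cite[Theorem 7.1]{COSW04}}]\label{fact:matroid}
The monomials of a nonzero homogeneous multilinear real stable polynomial are the bases of a matroid.
\end{fact}

\subsection{Ground States and Correlations}
Fix a torus $\Lambda$, and use the basis indexed by the sets $X\subseteq\Lambda$ of occupied sites. The off-diagonal entries of $H$ are nonpositive, and $H$ is irreducible on the sets of each size $N$. By the Perron--Frobenius theorem, its lowest $N$-particle eigenvalue $E(N)$ is simple and has a unit eigenvector $\psi_N$ that is positive on all sets of size $N$. Hence $\psi_N$ is invariant under every permutation of the sites that preserves $H$. For $\mu\in\R$ put
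$$P_\Lambda(\mu)=\frac1V\max_N\big(\mu N-E(N)\big),\qquad K=H-\mu\hN+VP_\Lambda(\mu).$$
We always take $\psi=\psi_N$ for a maximizing $N$. Thus $K\succeq0$ and $K\psi=0$.

For operators $b_1,\dots,b_k$ and times $t_1\geq\dots\geq t_k$, define
$$\ip{b_1(t_1)\cdots b_k(t_k)}=\ip{\psi,b_1e^{-(t_1-t_2)K}b_2\cdots e^{-(t_{k-1}-t_k)K}b_k\psi}.$$
If the times are not in this order, we first sort the factors, keeping ties in the written order. A \emph{point} is a pair $u=(x,s)$ of a site and a time, and $a(u)$ stands for $a_x(s)$. The distance between two points is the larger of their distances in space and in time. The \emph{Green function} is
$$G(u,v)=\ip{a^\dagger(u)a(v)}.$$
For $t\geq0$, $e^{-tK}$ is a contraction with nonnegative entries, so $0\leq G\leq1$. For sites $x,y$ we write $G(x,y)=\ip{\psi,a_x^\dagger a_y\psi}$.

\subsection{Stability of Correlations}
The next lemma is the only place where we use the bound on $U$ in \eqref{eq:cond}.

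\begin{lemma}\label{lem:stable}
Let each of $b_1,\dots,b_k$ be of the form $a_x$ or $a_x^\dagger$, and let $t_1,\dots,t_k\in\R$. Then
$$f(\xi)=\sum_{I\subseteq[k]}\Big\langle\prod_{i\in I}b_i(t_i)\Big\rangle\prod_{i\in I}\xi_i$$
is bistable, where the variables of the operators $a_x$ form the first group and those of the operators $a_x^\dagger$ form the second.
\end{lemma}
\begin{proof}
Define the \emph{symbol} of a matrix $T$ by $p_T(\by,\bz)=\sum_{X,X'}T(X,X')\by^X\bz^{X'}$. Matrix multiplication is an inner product of symbols:
$$p_{TT'}(\by,\bz)=\prod_{x}(1+\partial_{y'_x}\partial_{z'_x})\;p_T(\by,\bz')\,p_{T'}(\by',\bz)\Big|_{\by'=\bz'=0}.$$
By Facts \ref{fact:closure} and \ref{fact:contract}, matrices with bistable symbols are closed under products, tensor products and limits. The same holds for row and column vectors, and when each factor carries extra variables of its own. After sorting the times,
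$$f=\ip{\psi,(1+\xi_1b_1)e^{-(t_1-t_2)K}(1+\xi_2b_2)\cdots(1+\xi_kb_k)\psi}.$$
So it suffices to check the symbol of each factor.

\emph{One site.} The symbols of $e^{\lambda n_x}$, $1+\xi a_x$ and $1+\xi a_x^\dagger$ are $1+e^\lambda yz$, $1+(y+\xi)z$ and $1+y(z+\xi)$. They are bistable, because a product of two numbers in the upper half plane is never a positive real.

\emph{Two sites.} Let $h=-J(a_1^\dagger a_2+a_2^\dagger a_1)+U(n_1-\frac12)(n_2-\frac12)$ and $t\geq0$. The symbol of $e^{-th}$ is
$$p=\alpha(1+y_1y_2z_1z_2)+\beta(y_1z_1+y_2z_2)+\gamma(y_1z_2+y_2z_1),$$
where $\alpha=e^{-tU/4}$, $\beta=e^{tU/4}\cosh tJ$ and $\gamma=e^{tU/4}\sinh tJ$. Condition \eqref{eq:cond} gives $0<\beta-\gamma\leq\alpha\leq\beta+\gamma$. We have $p(\by,-\bz)=z_1z_2\,Q(y_1,y_2,-1/z_1,-1/z_2)$, where
$$Q=\alpha(y_1y_2+z_1z_2)+\beta(y_1z_2+y_2z_1)+\gamma(y_1z_1+y_2z_2).$$
The map $z\mapsto-1/z$ preserves the upper half plane, so we need $Q$ to be stable. Its Hessian has eigenvalues $\alpha+\beta+\gamma$, $\alpha-\beta-\gamma$, $\beta-\alpha-\gamma$ and $\gamma-\alpha-\beta$, of which only the first is positive. Suppose that $Q({\bf u}+i{\bf v})=0$ with ${\bf u}$ real and ${\bf v}>0$. Then ${\bf u}$ and ${\bf v}$ are $Q$-orthogonal, and $Q({\bf u})=Q({\bf v})>0$. So $Q$ is positive definite on a plane, a contradiction.

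\emph{The remaining factors.} By the Trotter product formula, $e^{-tH}$ and $e^{-tK}$ have bistable symbols for $t\geq0$. The indicator vector ${\bf1}_N$ of the sets of size $N$ has an elementary symmetric polynomial as its symbol. Finally, $\psi$ is the limit of $e^{-tH}{\bf1}_N/\|e^{-tH}{\bf1}_N\|$ as $t\to\infty$, so its symbol is real stable.
\end{proof}

\begin{corollary}\label{cor:convex}
On every torus, $E(N)$ is convex in $N$, and $|E(N+1)-E(N)|\leq\mu_0$ for a constant $\mu_0$ that depends only on $H$.
\end{corollary}
\begin{proof}
In the symbol of $e^{-tH}$, set all $y_x=\lambda$ and all $z_x=1$. The result $\sum_N\ip{{\bf1}_N,e^{-tH}{\bf1}_N}\lambda^N$ is real rooted, so its coefficients are log-concave by Newton's inequalities. As $t\to\infty$, $-t^{-1}\log\ip{{\bf1}_N,e^{-tH}{\bf1}_N}\to E(N)$, which gives convexity. It remains to bound the first and last increments. Up to sign, these are eigenvalues of the Hamiltonians of one particle and of one hole, whose absolute row sums are bounded.
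\end{proof}

For $|\mu|>\mu_0$ the density is $0$ or $q$. So from now on all chemical potentials satisfy $|\mu|\leq\mu_0+1$.

Our main inequality comes from the discriminant condition for stable polynomials in four variables (compare \cite[Section 6]{Bra07}).

\begin{lemma}\label{lem:four}
Let $u,v,u',v'$ be points with $u'\neq v$, and let $Z=G(u,v')G(u',v)$. Then
$$\big|\ip{a^\dagger(u)a(v)a^\dagger(u')a(v')}-G(u,v)G(u',v')\big|\leq2\sqrt{G(u,v)Z}+Z.$$
\end{lemma}
\begin{proof}
Let $W\geq0$ be the four-point function, and let $Y=G(u,v)G(u',v')$. Correlations with unequal numbers of $a$ and $a^\dagger$ vanish. So Lemma \ref{lem:stable} says that
$$1+G(u,v)yz+G(u',v')y'z'+G(u,v')y'z+G(u',v)yz'+Wyy'zz'$$
is bistable. Set $z'=1$ and $y'=\theta\in\R$. Fact \ref{fact:rayleigh} gives
$$\big(G(u,v)+W\theta\big)\big(1+G(u',v')\theta\big)-Z\theta\geq0\qquad\text{for all }\theta\in\R.$$
Hence $(W+Y-Z)^2\leq4WY$, and so $|\sqrt W-\sqrt Y|\leq\sqrt Z$. Therefore $|W-Y|\leq\sqrt Z(2\sqrt Y+\sqrt Z)$. The lemma follows since $Y\leq G(u,v)$.
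\end{proof}

\subsection{Helical Tori and Locality}
For integers $m>2r$ and $V\geq m^{d+1}$, the \emph{helical torus} $\Lambda_{m,V}$ is defined by the kernel of the map
$$\Z^d\to\Z/V,\qquad x\mapsto x_1+mx_2+\dots+m^{d-1}x_d.$$
Nonzero elements of this kernel have norm at least $m$. The cells of $\Lambda_{m,V}$ form a ring $\Z/V$, and $H$ is invariant under the shift by one cell. If $|x-y|$ denotes the distance between the cells of $x$ and $y$ along this ring, then
\begin{equation}\label{eq:ring}
|x-y|\leq m^d\dist(x,y).
\end{equation}

\begin{fact}\label{fact:pressure}
The limit $P$ exists. We have $|P_\Lambda-P|\leq C/L$ on the torus of side $L$, and $|P_\Lambda-P|\leq C/m$ on $\Lambda_{m,V}$.
\end{fact}
\begin{proof}
Let $P_m$ be the pressure of a cube of side $m$ with free boundary. Suppose that disjoint copies of this cube cover all but a fraction $\eta$ of a torus. Deleting the terms of $H-\mu\hN$ that do not belong to one of the cubes changes it by at most $CV(1/m+\eta)$ in norm. So $|P_\Lambda-P_m|\leq C(1/m+\eta)$.

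On the torus of side $L$ we can take $\eta\leq dm/L$. This shows that $P$ exists and that $|P-P_m|\leq C/m$. Taking $m=L$ and $\eta=0$ gives the first bound. In $\Lambda_{m,V}$, any $m^d$ consecutive cells are the image of a cube, so we can take $\eta\leq m^d/V\leq1/m$.
\end{proof}

For an operator $b$ at a site $x$, let $\tau_t(b)=e^{itK}be^{-itK}$. Define $\tau_t^R(b)$ in the same way, using only the terms of $H-\mu\hN$ supported in the ball of radius $R$ around $x$. It is supported in that ball.

\begin{fact}[Lieb--Robinson bound \cite{LR72}; see {\cite[Section 3]{NSY19}}]\label{fact:LR}
On every torus, if $\|b\|\leq1$ and $|t|\leq cR$, then $\|\tau_t(b)-\tau_t^R(b)\|\leq Ce^{-cR}$.
\end{fact}

Finally, we measure the low energy weight of one added particle or hole by
$$w(\delta)=\max_x\ \max_{b\in\{a_x,a_x^\dagger\}}\|1_{[0,\delta]}(K)\,b\psi\|^2 .$$

\section{Applications}\label{sec:app}
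\subsection{Applications to Gaps and Correlations}
\begin{proof}[Proof of Theorem \ref{thm:gap}]
Let $\Lambda$ be the torus of side $L$, let $\rho=N/L^d$, and let $g$ be the gap in the statement. By Corollary \ref{cor:convex} we have $0\leq g\leq2\mu_0$, so we may assume that $L$ is large. Put $\mu=\frac12(E(N+1)-E(N-1))$. By convexity of $E$, the function $P_\Lambda$ is affine with slope $\rho$ on $[\mu-g/2,\mu+g/2]$.

Let $C_1$ be the constant in Fact \ref{fact:pressure}, and let $\delta=(5C_1/L)^{1/(20d)}$. Suppose that $g\geq2\delta$. Then $D_\delta P(\mu)\leq4C_1/L<\delta^{20d}$, so by Theorem \ref{thm:main} some integer $k$ is a density at $\mu$. Hence
$$\rho-\frac{2C_1}{L\delta}\leq\frac{P(\mu)-P(\mu-\delta)}\delta\leq k\leq\frac{P(\mu+\delta)-P(\mu)}\delta\leq\rho+\frac{2C_1}{L\delta}.$$
For large $L$ this contradicts $\dist(\rho,\Z)\geq L^{-1/2}$. So $g<2\delta$.
\end{proof}

For Theorem \ref{thm:corr} we also need the following finite size criterion. It is proved in Section \ref{sec:criterion}.

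\begin{lemma}\label{lem:criterion}
There is $\delta_1>0$ such that, on every torus, if $0<\delta\leq\delta_1$ and $w(\delta)\leq\delta^{5d}$, then
$$G(u,v)\leq2^{1-\delta^2\dist(u,v)/2}\qquad\text{for all points }u,v.$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:corr}]
Up to a phase, $\psi=\psi_N$. Let $\delta=1/t$, and suppose that $w(\delta)\leq\delta^{5d}$. For $s>0$,
$$G\big((x,0),(x,s)\big)=\ip{a_x^\dagger\psi,e^{-sK}a_x^\dagger\psi}\geq\ip{\psi_{N+1},a_x^\dagger\psi}^2\,e^{-s(E(N+1)-E(N)-\mu)},$$
and the overlap on the right is positive. Letting $s\to\infty$ in Lemma \ref{lem:criterion} gives $E(N+1)-E(N)-\mu\geq\frac12\delta^2\log2$. Negative $s$ gives the same bound on $E(N-1)-E(N)+\mu$. So the charge gap is at least $t^{-2}\log2\geq L^{-1/(25d)}\log2$. Since $L\geq t_0^{50d}$, this contradicts Theorem \ref{thm:gap} if $t_0$ is large.

Thus $w(1/t)>t^{-5d}$. The vectors $a_x\psi$ and $a_x^\dagger\psi$ have different particle numbers, so there are no cross terms, and $\max_x\ip{\psi,\sigma_xe^{-tK}\sigma_x\psi}\geq e^{-1}w(1/t)$.
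\end{proof}

\subsection{Applications to Antiferromagnets}
Take a connected, periodic, bipartite graph of finite range, with periodic spins $S_i$ and periodic Hamiltonian
$$\sum_{\{i,j\}}I_{ij}\big(S_i^{(1)}S_j^{(1)}+S_i^{(2)}S_j^{(2)}+\lambda_{ij}S_i^{(3)}S_j^{(3)}\big),\qquad I_{ij}>0,\quad|\lambda_{ij}|\leq1.$$
Rotate the spins on one side of the bipartition by $\pi$ about the third axis. This changes the sign of the first two terms. The result is invariant under all the original translations, including those that exchange the two sides.

Next, write each spin $S_i$ as a sum of $2S_i$ spins $\frac12$, and read spin up as occupied. Up to a constant we obtain \eqref{eq:H}, with $J_{xy}=I_{ij}/2$ and $U_{xy}=\lambda_{ij}I_{ij}$, so \eqref{eq:cond} holds. The original model is the restriction to the vectors that are symmetric in the $2S_i$ copies of each $i$. Every $\psi_N$ is such a vector, so both models have the same energies $E(N)$.

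If $S$ is the sum of the spins in a cell and $M$ is the magnetization per cell, then the density is $S+M$. Since $2S\in\Z$, Theorem \ref{thm:main} shows that every plateau has $S-M\in\Z$. For example, a spin-$\frac12$ ladder with an odd number of legs and open rungs has no spin gap, whatever the strength of its rungs.

\begin{proof}[Proof of Corollary \ref{cor:heis}]
The statement on plateaus was just proved. By the Lieb--Mattis theorem \cite{LM62}, the ground state at zero field is a unique singlet. It has $N=SL^d$, and $E(N+1)=E(N-1)$ is the lowest triplet energy. Since $\dist(S,\Z)=\frac12$, item 1 follows from Theorem \ref{thm:gap}.

In the rotated model, $S_0^{(1)}$ is $\frac12\sum_x\sigma_x$ over the sites of one cell. All terms $\ip{\psi,\sigma_xe^{-tK}\sigma_y\psi}$ are nonnegative. So item 2 follows from Theorem \ref{thm:corr} and translation invariance.

For $j\neq0$, rotation invariance gives $|\ip{\psi,{\bf S}_0\cdot{\bf S}_j\psi}|=\frac32\sum G(x,y)$, where $x$ and $y$ range over the cells $0$ and $j$. For $d=1$ the helical torus is the usual ring. If the sums in item 3 were bounded along a subsequence, Theorem \ref{thm:ring} below would give $S\in\Z$.
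\end{proof}

\section{Exponential Decay}\label{sec:decay}
The goal of this section is the following statement.

\begin{theorem}\label{thm:decay}
There is $\delta_0>0$ such that, on every torus, if $0<\delta\leq\delta_0$ and $D_\delta P_\Lambda(\mu)\leq2\delta^{20d}$, then
$$G(x,y)\leq2^{1-\delta^2\dist(x,y)/32}\qquad\text{for all sites }x,y.$$
\end{theorem}

The hypothesis allows an energy error proportional to the volume. This is what will let us pass from $\Z^d$ to a helical torus. Theorem \ref{thm:decay} follows from the next lemma and from Lemma \ref{lem:criterion}, applied with $\delta/4$.

\begin{lemma}\label{lem:weight}
There is $\delta_2>0$ such that, on every torus, if $0<\delta\leq\delta_2$ and $D_\delta P_\Lambda(\mu)\leq2\delta^{20d}$, then $w(\delta/4)\leq(\delta/4)^{5d}$.
\end{lemma}
\begin{proof}
Suppose that $b\in\{a_x,a_x^\dagger\}$ violates the conclusion. Let $\epsilon=\pm1$ be its charge, so that $[\hN,b]=\epsilon b$. We lower the energy $K'=K-\epsilon\delta\hN$ by creating cheap excitations at a positive density of places.

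Fix a smooth $\chi$ with $1_{[-1/4,1/4]}\leq\chi\leq1_{[-1/2,1/2]}$, and write $\chi(E)=\int f(t)e^{itE}dt$ with $f$ a Schwartz function. Put $R=\delta^{-2}$ and
$$A=\int f(t)\,\tau_{t/\delta}(b)\,dt,\qquad B=\int f(t)\,\tau^R_{t/\delta}(b)\,dt.$$
Then $A\psi=\chi(K/\delta)b\psi$. So $\|A\psi\|^2>(\delta/4)^{5d}$ and $\ip{A\psi,KA\psi}\leq\frac\delta2\|A\psi\|^2$. The operator $B$ is supported in a ball of radius $R$, has charge $\epsilon$, and satisfies $\|B\|\leq C$. Using Fact \ref{fact:LR} for $|t|\leq c/\delta$ and the decay of $f$ elsewhere, we get $\|A-B\|=O(\delta^\infty)$. Also $\|KA\psi\|\leq1$ and $\|KB\psi\|\leq\|[K,B]\|\leq CR^d$. Therefore, for small $\delta$,
\begin{equation}\label{eq:gain}
\ip{\psi,B^\dagger[K',B]\psi}=\ip{B\psi,KB\psi}-\delta\|B\psi\|^2\leq-\tfrac\delta2\|A\psi\|^2+O(\delta^\infty)\leq-g,
\end{equation}
where $g=c\delta^{5d+1}$.

Let $\mathcal L(O)=\frac12(B^\dagger[O,B]+[B^\dagger,O]B)$. This is a Lindblad generator, so for $s\geq0$ the map $e^{s\mathcal L}$ is unital, completely positive and a contraction. It acts only on the ball that supports $B$, and $\|\mathcal L^2K'\|\leq CR^d$. Taylor's formula and \eqref{eq:gain} give
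$$\ip{\psi,(e^{s\mathcal L}K'-K')\psi}\leq-sg+Cs^2R^d.$$
For $s=g/(2CR^d)$ the right side equals $-g^2/(4CR^d)$.

Choose a maximal set of cells at mutual distances greater than $2R+r$. It has at least $cVR^{-d}$ elements. Let $\Phi$ be the composition of the corresponding translates of $e^{s\mathcal L}$. The balls are disjoint, and no term of $K'$ meets two of them, so the changes in energy add up. They are all equal, because $\psi$ is translation invariant. Since $\Phi$ is positive and unital,
$$V\big(P_\Lambda(\mu)-P_\Lambda(\mu+\epsilon\delta)\big)=\lambda_{\min}(K')\leq\ip{\psi,\Phi(K')\psi}\leq-\epsilon\delta N-cVg^2R^{-2d}.$$
By the definition of $P_\Lambda$, we also have $V(P_\Lambda(\mu)-P_\Lambda(\mu-\epsilon\delta))\leq\epsilon\delta N$. Adding the two inequalities gives $D_\delta P_\Lambda(\mu)\geq c\delta^{14d+2}$. For small $\delta$ this exceeds $2\delta^{20d}$, a contradiction.
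\end{proof}

\subsection{The Finite Size Criterion}\label{sec:criterion}
We now prove Lemma \ref{lem:criterion}. Put $R=\delta^{-2}$, and take $\delta$ small enough that $R\geq2r$. The first step, which does not use stability, makes $G$ small at distance $R/2$.

\begin{claim}\label{claim:small}
If $\delta$ is small, $w(\delta)\leq\delta^{5d}$ and $\dist(u,v)\geq R/2$, then $G(u,v)\leq2\delta^{5d}$.
\end{claim}

We postpone its proof, and first turn it into exponential decay. Fix $u=(x,s)$ and $v=(y,t)$ with $\dist(u,v)\geq2R$, and let
$$G^*=\sup\{G(u',v):\dist(u,u')\leq2R\}.$$
It suffices to show that
\begin{equation}\label{eq:half}
G(u,v)\leq G^*/2.
\end{equation}
Indeed, \eqref{eq:half} and induction on $k$ give $G\leq2^{-k}$ at all distances at least $2kR$, which implies the lemma.

Let $\mathcal B$ be the ball of radius $R$ around $x$, and let $N_{\mathcal B}=\sum_{z\in\mathcal B}n_z$. For sites $z,z'$ and a time $\theta$, put
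$$T_\theta(z,z')=\ip{a^\dagger(u)\,a(v)\,a_z^\dagger(\theta)\,a_{z'}(\theta)}-G(u,v)G(z,z').$$
We follow the excess charge in the ball,
$$F(\theta)=\ip{a^\dagger(u)\,a(v)\,N_{\mathcal B}(\theta)}-G(u,v)\ip{\psi,N_{\mathcal B}\psi}=\sum_{z\in\mathcal B}T_\theta(z,z),$$
as $\theta$ runs through $[s-R,s+R]$. Since $[N_{\mathcal B},a_x^\dagger]=a_x^\dagger$, the function $F$ jumps up by $G(u,v)$ at $\theta=s$. If $t$ lies in this interval, then $y\notin\mathcal B$, so $a_y$ commutes with $N_{\mathcal B}$ and causes no jump. For $\theta\notin\{s,t\}$, differentiation replaces $N_{\mathcal B}(\theta)$ by the commutator
$$[K,N_{\mathcal B}]=\sum_{z\in\mathcal B,\,z'\notin\mathcal B}J_{zz'}(a_z^\dagger a_{z'}-a_{z'}^\dagger a_z)$$
at time $\theta$. As $G(z,z')=G(z',z)$, we obtain the Ward identity
\begin{equation}\label{eq:ward}
G(u,v)=\sum_{z\in\mathcal B}\big(T_{s+R}(z,z)-T_{s-R}(z,z)\big)-\int_{s-R}^{s+R}\sum_{z\in\mathcal B,\,z'\notin\mathcal B}J_{zz'}\big(T_\theta(z,z')-T_\theta(z',z)\big)\,d\theta.
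\end{equation}

Every point $(z,\theta)$ or $(z',\theta)$ that contributes to \eqref{eq:ward} is at distance between $R/2$ and $2R$ from $u$. It differs from $v$, except possibly at one value of $\theta$ in the integral. Put $\beta=(2\delta^{5d}G^*)^{1/2}$. By Lemma \ref{lem:four} and Claim \ref{claim:small}, each $|T_\theta|$ is at most $2\beta\sqrt{G(u,v)}+\beta^2$. The total weight of the terms is
$$\Sigma=2|\mathcal B|+4R\sum_{z\in\mathcal B,\,z'\notin\mathcal B}J_{zz'},\qquad1\leq\Sigma\leq CR^d.$$
So $G(u,v)\leq\Sigma\,(2\beta\sqrt{G(u,v)}+\beta^2)$, which forces $\sqrt{G(u,v)}\leq3\Sigma\beta$. Therefore
$$G(u,v)\leq18\,\Sigma^2\delta^{5d}G^*\leq C\delta^dG^*.$$
For small $\delta$ this gives \eqref{eq:half}.

\begin{proof}[Proof of Claim \ref{claim:small}]
We have $G(u,v)=\ip{b\psi,e^{-\theta K}b'\psi}$, where $\theta\geq0$ is the distance in time and $b,b'$ are creation or annihilation operators at the two sites. By Cauchy--Schwarz, the energies in $[0,\delta]$ contribute at most $w(\delta)$. If $\theta\geq R/2$, the other energies contribute at most $e^{-1/(2\delta)}$, and we are done.

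Otherwise the two sites are at distance at least $R/2$. Fix a smooth $\phi:\R\to[0,1]$ that vanishes on $(-\infty,\frac12]$ and equals $1$ on $[1,\infty)$. Let $M=\delta^{-3d}$ and
$$g(E)=e^{-\theta E}\phi(E/\delta)\big(1-\phi(E/M)\big).$$
For $E\geq0$ we have $|e^{-\theta E}-g(E)|\leq1_{[0,\delta]}(E)+1_{[M/2,\infty)}(E)$. Also $\|Kb\psi\|\leq\|[K,b]\|\leq C$, and likewise for $b'$. Hence
\begin{equation}\label{eq:cut}
|G(u,v)-\ip{b\psi,g(K)b'\psi}|\leq w(\delta)+CM^{-2}\leq\delta^{5d}+C\delta^{6d}.
\end{equation}
The function $g$ is supported in $[\delta/2,M]$, and $|g^{(k)}|\leq C_k\delta^{-k}$ uniformly in $\theta$. So $g(E)=\int h(t)e^{itE}dt$, where $|h(t)|\leq C_kM(\delta|t|)^{-k}$ for every $k\geq0$. Since $g(-K)=0$,
$$\ip{b\psi,g(K)b'\psi}=\int h(t)\,\ip{\psi,[b^\dagger,\tau_t(b')]\psi}\,dt.$$
By Fact \ref{fact:LR} with radius $R/3$, the commutator has norm at most $Ce^{-cR}$ for $|t|\leq cR$. It has norm at most $2$ for all $t$. So, for every $k\geq2$, the integral is at most $CMRe^{-cR}+C_kMR(\delta R)^{-k}$ in absolute value. This is $O(\delta^\infty)$, and the claim follows from \eqref{eq:cut}.
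\end{proof}

\section{Integrality}\label{sec:int}
On a helical torus of fixed thickness $m$, the model is a ring with one cell per period. We show that on such a ring, decay of the Green function alone makes the density an integer.

\begin{theorem}\label{thm:ring}
Fix $m$. Consider ground states $\psi_N$ on $\Lambda_{m,V}$ along a sequence with $V\to\infty$ and $N/V\to\rho$. If $\max_x\sum_y|x-y|\,G(x,y)$ stays bounded, then $\rho\in\Z$.
\end{theorem}

This is the last ingredient of the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $|\mu|\leq\mu_0$. Take $\delta_0\leq1$ from Theorem \ref{thm:decay}, and suppose that $D_\delta P(\mu)<\delta^{20d}$ for some $0<\delta\leq\delta_0$. We must find an integer density at $\mu$.

Fix a large $m$. By Fact \ref{fact:pressure}, every $\Lambda=\Lambda_{m,V}$ satisfies $D_\delta P_\Lambda(\mu)\leq2\delta^{20d}$. By Theorem \ref{thm:decay} and \eqref{eq:ring}, $G(x,y)$ decays exponentially in $|x-y|$, uniformly in $V$. So by Theorem \ref{thm:ring}, $N/V$ tends to an integer $k_m\in\{0,\dots,q\}$ along a subsequence. We have $P_\Lambda(\mu')\geq P_\Lambda(\mu)+(\mu'-\mu)N/V$ for all $\mu'$. In the limit, Fact \ref{fact:pressure} gives
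$$P(\mu')\geq P(\mu)+k_m(\mu'-\mu)-C/m\qquad\text{for }|\mu'-\mu|\leq1.$$
Some integer $k$ equals $k_m$ for infinitely many $m$. It is a subgradient of the convex function $P$ at $\mu$.
\end{proof}

To prove Theorem \ref{thm:ring} we must rule out a crystal. The following lemma does this, and we prove it in Section \ref{sec:factor}.

\begin{lemma}\label{lem:factor}
Let $f(\by,\bz)$ be multilinear and bistable, with nonnegative coefficients and constant term $1$. Suppose that each monomial has the same degree in $\by$ as in $\bz$. Partition all the variables into two sets $A$ and $B$, and suppose that no monomial of degree two meets both sets. Then $f=f_Af_B$, where $f_A$ and $f_B$ are obtained from $f$ by setting the variables outside $A$, respectively $B$, to zero.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:ring}]
Let $M$ be the bound in the hypothesis. Pass to a subsequence along which the expectation of every local operator converges. The limit is a shift invariant state $\omega$ on the sites $\Z\times[q]$. Under $\omega$ the occupation numbers form a stationary random process. Let $\vartheta$ be the shift, and let $\nu_j\in\Z$ be the number of particles in cell $j$. Its mean is $\rho$.

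\emph{The process is mixing.} For a finite set $X$ of sites, put $n_X=\prod_{x\in X}n_x$. These functions span a dense subspace of $L^2$. So we need to show that $\omega(n_Xn_{X'+j})\to\omega(n_X)\omega(n_{X'})$ as $j\to\infty$. For large $j$, consider
$$f_j(\by,\bz)=\omega\Big(\prod_{x\in X\cup(X'+j)}(1+z_xa_x^\dagger)(1+y_xa_x)\Big),$$
where we identify the variables of $X'+j$ for different $j$. By Lemma \ref{lem:stable} and Fact \ref{fact:closure}, $f_j$ is bistable. Its coefficients lie in $[0,1]$, its constant term is $1$, and each monomial has equal degrees in $\by$ and $\bz$. A monomial of degree two that meets both $X$ and $X'+j$ has coefficient $O(M/j)$. So Lemma \ref{lem:factor} applies to every limit point of the $f_j$. Comparing the coefficients of the product of all variables gives the required limit.

\emph{The charge in an interval has bounded variance.} For $x\neq y$, Lemma \ref{lem:four} at equal times gives $|\mathrm{Cov}(n_x,n_y)|\leq3G(x,y)$. Let $I$ be the set of sites in an interval of cells of the finite ring. The total number of particles is fixed, so
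$$\mathrm{Var}\Big(\sum_{x\in I}n_x\Big)=-\sum_{x\in I,\,y\notin I}\mathrm{Cov}(n_x,n_y)\leq3\sum_{x\in I,\,y\notin I}G(x,y)\leq3qM.$$
The last step holds because at most $|x-y|$ translates of a pair $(x,y)$ have the first site inside $I$ and the second outside. Passing to the limit, the sums $s_\ell=\sum_{j=0}^{\ell-1}(\nu_j-\rho)$ are bounded in $L^2$.

\emph{These two properties force $\rho\in\Z$.} Here we follow \cite{AGL01}. The averages $g_k=\frac1k\sum_{\ell=1}^ks_\ell$ are bounded in $L^2$, and
$$g_k-g_k\circ\vartheta=\nu_0-\rho-\tfrac1k\,s_k\circ\vartheta.$$
So a weak limit point $g$ satisfies $g-g\circ\vartheta=\nu_0-\rho$. Since $\nu_0$ is an integer, $\varphi=e^{2\pi ig}$ satisfies $\varphi\circ\vartheta=e^{2\pi i\rho}\varphi$. Therefore $\mathbb E[\bar\varphi\cdot(\varphi\circ\vartheta^j)]=e^{2\pi i\rho j}$. By mixing, the left side converges as $j\to\infty$. The right side converges only if $\rho\in\Z$.
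\end{proof}

\subsection{Factorization}\label{sec:factor}
\begin{proof}[Proof of Lemma \ref{lem:factor}]
Let $p(\by,\bz)=f(\by,1/\bz)\prod_iz_i$. This polynomial is multilinear and homogeneous, with nonnegative coefficients. It is real stable, because $f(\by,-\bz)$ is real stable and $z\mapsto-1/z$ preserves the upper half plane. By Fact \ref{fact:matroid}, its monomials are the bases of a matroid.

The constant term of $f$ gives the basis $X_0$ that consists of all the variables $z_i$. The bases at one exchange from $X_0$ correspond to the monomials of $f$ of degree two. By assumption, none of these exchanges alters the linear function $X\mapsto|X\cap A|$. On the bases of a matroid, a local optimum of a linear function is a global optimum. So $X_0$ both maximizes and minimizes $|X\cap A|$, and $p$ is homogeneous in the variables of $A$.

Denote all the variables by $\xi_i$. On the positive orthant, Euler's identity says that $\sum_{i\in A}\xi_i\partial_i\log p$ is constant. Differentiating in a variable $j\in B$ gives
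$$\sum_{i\in A}\xi_i\,\partial_i\partial_j\log p=0.$$
Every term is nonpositive by Fact \ref{fact:rayleigh}, so every term vanishes. Hence, on the positive orthant, $p$ is a function of the variables in $A$ times a function of the variables in $B$. The same is then true of $f$. So, with the arguments grouped by $A$ and $B$, we have the polynomial identity
$$f(\xi_A,\xi_B)\,f(\xi'_A,\xi'_B)=f(\xi_A,\xi'_B)\,f(\xi'_A,\xi_B).$$
Setting $\xi'=0$ gives $f=f_Af_B$.
\end{proof}

\end{document}
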